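\documentclass{amsart}
\usepackage{amssymb, url, hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\newcommand{\F}{{\mathbf{F}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\A}{{\mathbf{A}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\BB}{{\mathcal{B}}}
\newcommand{\FF}{{\mathcal{F}}}
\newcommand{\gp}{{\mathfrak{p}}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1 & #2\\#3 & #4\end{smallmatrix}\right)}

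\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}{Example}

\title{On the central values of newforms with nontrivial character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11F67. Secondary: 11F33, 11F70, 11G40.}

\begin{document}

\maketitle

\section{Introduction}

\subsection{The problem}

Let $f$ be a cuspidal newform of level $N$, even weight $k$ and character $\omega$, and let $L(f,k/2)$ be the value of its $L$-function at the centre of the critical strip. If $\omega$ is trivial, the sign in the functional equation forces about half of these values to be zero. If $\omega$ is nontrivial, the functional equation relates $f$ to a different newform, and one expects a central zero to be a rare accident.

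\begin{problem}\label{prob1}
Fix $N$ and a nontrivial even character $\omega$ modulo $N$. Show that $L(f,k/2)\ne0$ for $100\%$ of the newforms of level $N$ and character $\omega$, ordered by weight.
\end{problem}

Forms with nontrivial character arise, for instance, on twisting forms for $\Gamma_0(N)$ by a fixed non-real character. In weight two such twists govern the growth of Mordell--Weil groups in abelian extensions, so the problem has an arithmetic counterpart in which the level varies.

\begin{problem}\label{prob2}
Let $F$ be an abelian number field, and let $F_0$ be the compositum of its subfields of degree at most two. Show that $\rank J_0(M)(F)-\rank J_0(M)(F_0)$ is $o(\dim J_0(M))$.
\end{problem}

We solve Problem~\ref{prob1} for every $N$ and $\omega$, and we bound the number of exceptions by the square root of the size of the family. The bound remains valid when a power of a suitable prime is added to the level.

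\begin{theorem}\label{main}
Let $\omega$ be a nontrivial even Dirichlet character modulo $N$, and let $p$ be a prime with $\omega(p)=1$. There is a constant $C$ such that, for all $n\ge0$ and $X\ge2$, at most $Cp^{n/2}X$ newforms $f$ of character $\omega$, level dividing $Np^n$ and weight $k\le X$ satisfy $L(f,k/2)=0$.
\end{theorem}

The total number of such newforms has order $p^nX^2$. A prime with $\omega(p)=1$ always exists, so the case $n=0$ carries no hypothesis. We solve Problem~\ref{prob2} only along certain towers of levels:

\begin{cor}\label{ranks}
Let $F$ be an abelian number field, and let $p\nmid N$ be a prime which is unramified in $F$, with residue degree at most two. Then
\[ \rank J_0(Np^n)(F)=\rank J_0(Np^n)(F_0)+O(p^{n/2}). \]
\end{cor}

The usual approach to such questions is through moments of $L$-values. For trivial character, Iwaniec and Sarnak \cite{IS} showed that at least half of the forms of sign $+1$ have nonzero central value, on average over the weight. For a fixed twist at large prime level, Duke \cite{Duke} found a proportion $\gg(\log N)^{-2}$ of nonzero values, and Kowalski, Michel and VanderKam \cite{KMV} a positive proportion. The closest result to ours is that of Xue \cite{Xue}. Using congruences modulo $2$, he proves that for a fixed \emph{quadratic} twist in level one, only $O(\sqrt k)$ of the central values of sign $+1$ in weight $k$ vanish. Those forms are self-dual. Almost complete non-vanishing is also known when the character varies, in twists of one form \cite{Rohrlich} or in certain Hida families \cite{PollackSerban}. For a fixed $\omega\ne1$ we know of no earlier result with proportion one.

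The proof has a $p$-adic half and an analytic half. We place the newforms in a completed space of modular symbols, which is a Banach representation of $\PGL_2(\Q_p)$, and break this space into finitely many components. Each newform supplies many vectors, namely the unipotent translates of a new vector, and it follows that few newforms lie on a proper closed subset of a component. Next we show that, on each component and for each value of a local sign, the central value vanishes either almost always or almost never (Thm.~\ref{dichotomy}). To exclude the first alternative we use this dichotomy at a second prime $\ell$. It shows that if a positive proportion of the central values vanish, then the same holds after a twist by the quadratic character modulo $\ell$. As there are only finitely many components at $p$, one of them would be annihilated by a great many quadratic twists, and a large sieve argument shows that this cannot happen.

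Thm.~\ref{dichotomy} is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, which splits the first cohomology of a symplectic rank two representation of $\Gal(\Qpb/\Q_p)$ into two lines. The idea of such a splitting is theirs. It needs self-duality only at $p$, and this is the role of the condition $\omega(p)=1$. We derive the version we need directly from the representation theory of $\GL_2(\Q_p)$, so that no hypothesis on residual representations is required.

\section{Basic Observations}

\subsection{Banach representations}

Fix a prime $p$ and embeddings of $\overline\Q$ in $\C$ and $\Qpb$. Let $L$ be a sufficiently large finite extension of $\Q_p$, with integers $\OO$, uniformiser $\varpi$ and residue field $\F$. Put $G=\PGL_2(\Q_p)$ and $K=\PGL_2(\Z_p)$, and let $K_n$ be the image of $1+p^nM_2(\Z_p)$. We write
\[ a=\stbt p001,\qquad w=\stbt0110,\qquad u(x)=\stbt1x01,\qquad \bar u(x)=\stbt10x1. \]
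For $n\ge2$ the group $K_n$ is uniform, with ordered basis $g_1=u(p^n)$, $g_2=\diag(1+p^n,1)$, $g_3=\bar u(p^n)$. The graded ring of $\F[[K_n]]$ for its augmentation ideal is the polynomial ring on the symbols of the $g_i-1$ \cite[Thm.~7.24]{DDMS}. In particular $\Lambda=\OO[[K_2]]$ is a Noetherian domain.

By a \emph{Banach representation} of $G$ or $K$ we mean an admissible unitary one over $L$. These form an abelian category \cite{ST}. The \emph{dual lattice} of a Banach representation $\Pi$ is the $\OO$-dual of its unit ball. It is a finitely generated $\Lambda$-module, whose rank we call the rank of $\Pi$. Rank is additive in exact sequences.

For even $k\ge2$ let $W_k=\Sym^{k-2}\otimes\det^{1-k/2}$. Let $\xi_k\in W_k$ be a nonzero vector of weight zero; then $w\xi_k=(-1)^{k/2-1}\xi_k$. A vector of $\Pi$ is \emph{locally $W_k$-algebraic} if it generates a sum of copies of $W_k$ under some open subgroup. Let $\Pi(n,X)$ be the sum, over even $k\le X$, of the $W_k$-isotypic subspaces of $\Pi$ for the group $K_n$.

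The following is a form of a bound of Harris \cite{Harris}, which was applied to automorphic multiplicities in \cite{CE}. The device of trading weight for level modulo $p$ is that of Marshall \cite{Marshall}.

\begin{lemma}\label{harris}
If $\Pi$ has rank zero, then $\dim\Pi(n,X)\ll(p^nX)^2$ for $n\ge2$ and $X\ge2$.
\end{lemma}

\begin{proof}
The dual lattice is a quotient of a finite sum of modules $\Lambda/\Lambda t$ with $t\notin\varpi\Lambda$. We may therefore assume that $\Pi$ is the space of continuous functions $\phi\colon K_2\to L$ killed by right translation by $t$, with $K_2$ acting on the left.

Let $\phi\in\Pi(n,X)$ take values in $\OO$, and fix $g\in K_2$. Parametrise $K_n$ by $h=\stbt{1+p^nx}{p^ny}{p^nz}{1}$ with $(x,y,z)\in\Z_p^3$. Then $\phi(hg)=P(x,y,z)/(\det h)^{\lfloor X/2\rfloor}$ for a polynomial $P$ of degree at most $X$. Since $\det h\equiv1\pmod p$, the polynomial $P$ is $\OO$-valued and is congruent to $\phi(hg)$ modulo $p$. Its Mahler expansion shows that $P$ modulo $p$ is periodic modulo $p^r$, where $X<p^r\le pX$. Hence $\phi$ modulo $\varpi$ is a function on $K_2/K_{n+r}$, and
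\[ \dim\Pi(n,X)\le\dim\big(\F[K_2/K_{n+r}]\big/\F[K_2/K_{n+r}]t\big). \]
The $m$th power of the augmentation ideal vanishes in this group algebra for $m=3p^{n+r}$. So the right-hand side is at most the dimension of the part of degree less than $m$ of a polynomial ring in three variables modulo the symbol of $t$. This is $O(m^2)$.
\end{proof}

In the opposite direction, a representation of positive rank has locally algebraic vectors of every type; compare \cite{EP}.

\begin{lemma}\label{lower}
Let $\Pi$ be a Banach representation of $K$ of positive rank, let $\tau$ be a nonzero finite-dimensional representation of $K/K_1$, and let $j\in\{0,2\}$. Then for large $X$
\[ \sum_{k\le X,\ k\equiv j\ (4)}\dim\Hom_K(\tau\otimes W_k,\Pi)\gg X^2. \]
\end{lemma}

\begin{proof}
The group $K$ has no nontrivial finite normal subgroup, so $\F[[K]]$ is prime \cite[Thm.~A]{AB}, and hence so is $\OO[[K]]$. Its ring of fractions, obtained by inverting $\Lambda\setminus\{0\}$, is therefore simple Artinian. If $M$ is the dual lattice of $\Pi$, it follows on clearing denominators that there is an $\OO[[K]]$-linear map $M^r\to\OO[[K]]$ with $\Lambda$-torsion cokernel, for some $r$. Dually, there is a map $C(K,L)\to\Pi^r$ whose kernel has rank zero. The space $\Hom_K(\tau\otimes W_k,C(K,L))$ has dimension $(k-1)\dim\tau$. The kernel contributes $O(X)$ to the sum, by Lemma~\ref{harris} applied with $n=2$ to dyadic ranges of $k$.
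\end{proof}

\subsection{New vectors}\label{newvectors}

Let $\pi$ be an infinite-dimensional irreducible smooth representation of $G$ over $\Qpb$, of conductor $p^c$. We use the theory of new vectors \cite{Casselman}. The next lemma is the local form of the fact that the twists of a newform span a space of unipotent translates. For a primitive supercuspidal $\pi$, this is the type space of Loeffler and Weinstein \cite[\S4]{LW}.

\begin{lemma}\label{typespace}
If $n\ge1$ and $c\le2n$, then $\dim\pi^{K_n}\ge(p-1)p^{n-1}$.
\end{lemma}

\begin{proof}
Let $v$ be the characteristic function of $\Z_p^\times$ in the Kirillov model. It is the new vector if $c\ge2$, and has level $p^2$ otherwise. So it is fixed by $a^{-n}K_na^n$. This group is normalised by $u(p^{-n}\Z_p)$, and the translates of $v$ under $u(p^{-n}\Z_p)$ span the space of functions on $(\Z/p^n\Z)^\times$.
\end{proof}

Let $\gamma$ be a topological generator of $\Z_p^\times$ if $p$ is odd, and let $\gamma=5$ if $p=2$. The closed subgroup which it generates has index $e=1$ or $e=2$ respectively. We identify $\gamma$ with $\diag(\gamma,1)$.

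Let $\eta$ be one of the $e$ characters of $\Q_p^\times$ which are trivial on $\gamma$ and $p$, and let $\pi^\eta$ be the $\eta$-eigenspace of $\diag(\Z_p^\times,1)$ in $\pi$. The Mellin transform on the Kirillov model shows that $\pi^\eta$ is free of rank one over $\Qpb[a^{\pm1}]$, generated by the new vector $v_\eta$ of $\pi\otimes(\eta\circ\det)$. Thus $\pi^\eta/(a-1)\pi^\eta$ is a line spanned by $v_\eta$. The element $w$ acts on this line by $\eta(-1)\eps(\pi\otimes\eta)$, where $\eps(\cdot)=\pm1$ denotes the Atkin--Lehner eigenvalue. Recall from \cite{AL} that $\eps(\pi\otimes\eta')=\eta'(-1)$ if $\pi$ is unramified and $\eta'$ is any character with $\eta'^2=1$.

\section{Unitary Representations}

\subsection{Generalities on blocks}

An absolutely irreducible Banach representation of $G$ is \emph{non-ordinary} if it is not a subquotient of the parabolic induction of a unitary character. This holds whenever it contains $\pi\otimes W_k$ with $\pi$ supercuspidal. We need three results from the $p$-adic Langlands correspondence, all valid for every $p$.

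\begin{theorem}\label{blocks}
Let $\Pi$ be a Banach representation of $G$ with dual lattice $M$. Let $\mathcal C$ be the category of closed $G$-stable subquotients of the modules $M^r$.
\begin{enumerate}
\item There is a commutative complete semi-local Noetherian $\OO$-algebra $Z$, with finite residue fields, which acts functorially on $\mathcal C$. There is an exact faithful $Z$-linear functor $\mathrm m$ from $\mathcal C$ to finitely generated $Z$-modules.
\item Let $L'/L$ be finite, and let $\Pi'\subset\Pi\otimes L'$ be a subrepresentation of finite length on which $Z$ acts through a homomorphism $Z\to L'$. If $\Pi'$ has an absolutely irreducible non-ordinary subquotient $\Pi_0$, then $\Pi'$ is a direct sum of copies of $\Pi_0$.
\item After extension of scalars, the semisimplified reduction of an absolutely irreducible Banach representation is either irreducible and supersingular, or contained in the semisimplification of a sum of two principal series.
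\end{enumerate}
\end{theorem}

\begin{proof}
Only finitely many blocks meet $M$. In (1), $Z$ is the product of their centres and $\mathrm m=\Hom(P,-)$ for a projective generator $P$; the finiteness assertions are \cite[Thm.~1.1 and Cor.~1.5]{PT}. For (2), see \cite[Thm.~1.2 and \S6]{PT}. There it is shown that such a $\Pi'$ corresponds to a module over the deformation ring of the Galois representation attached to $\Pi_0$, and the condition on $Z$ says that the maximal ideal kills this module. Part (3) is proved in \cite{CDP}.
\end{proof}

\subsection{Restriction to the split torus}

For a compact module $Y$ with an action of $G$, let $H_i(Y)$, for $i=0,1,2$, be the homology of the Koszul complex $Y\to Y^2\to Y$ of the commuting operators $\gamma-1$ and $a-1$. Put $Y_\gamma=Y/(\gamma-1)Y$. There is a natural surjection
\begin{equation}\label{edge}
H_1(Y)\to\ker(a-1\mid Y_\gamma).
\end{equation}
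If $\gamma-1$ is injective on $Y$, then \eqref{edge} is an isomorphism and $H_2(Y)=0$.

\begin{lemma}\label{euler}
Let $Y$ be the dual of a smooth representation $\sigma$ of $G$ of finite length over $\F$. Then the groups $H_i(Y)$ are finite, and
\[ \dim H_1(Y)-\dim H_0(Y)-\dim H_2(Y)=e\,d(\sigma), \]
where $d$ is additive and takes the values $0$, $1$ and $2$ on characters, principal series and supersingular representations respectively.
\end{lemma}

\begin{proof}
We may extend scalars, and it is enough to treat the three cases listed. Characters are clear. As a representation of the diagonal torus, a principal series contains $C_c^\infty(\Q_p^\times,\F)$ with codimension two. On the dual $\prod_\Z\F[[\Z_p^\times]]$ of this subspace, $\gamma-1$ is injective with cokernel $\prod_\Z\F^e$. On that cokernel $a-1$ is surjective with kernel $\F^e$.

If $\sigma$ is supersingular, then $Y\cong\varprojlim_\psi D^\sharp$, where $D$ is the $(\varphi,\Gamma)$-module of an irreducible two-dimensional Galois representation $V$ \cite{Berger, Colmez}. Here $a^{-1}$ acts by $\psi$, and $\gamma$ acts through $\Gamma$. The operator $\psi$ is topologically nilpotent on the kernel of the surjection $Y\to D^\sharp$, and is locally nilpotent on $D/D^\sharp$. So $\psi-1$ is bijective on both, and we may replace $Y$ by $D$ in the Koszul complex. The result is Herr's complex \cite{Herr}, which computes the cohomology of $V$ over an extension of $\Q_p$ of degree $e$. Tate's Euler characteristic formula gives the value $2e$.
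\end{proof}

The next lemma is a variant of the Mautner phenomenon.

\begin{lemma}\label{mautner}
Let $\Pi$ be a Banach representation of $G$, and let $y\in\Pi$ be fixed by $\gamma$.
\begin{enumerate}
\item If $ay=y$, then $y$ generates a finite-dimensional representation of $G$.
\item If $v=(a-1)y$ is locally $W_k$-algebraic, then $y$ is $K$-finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Pi$ is unitary, $\norm{(u(x)-1)a^{-m}y}=\norm{(u(p^mx)-1)y}$, which tends to $0$ as $m\to\infty$. Likewise $(\bar u(x)-1)a^my\to0$. In case (1), it follows that $y$ is fixed by all $u(x)$ and $\bar u(x)$, and these generate a subgroup of finite index in $G$.

In case (2), choose $r\ge2$ so that $v$ is killed by $(u(x)-1)^{k-1}$ and $(\bar u(x)-1)^{k-1}$ for all $x\in p^r\Z_p$. We have
\[ y=a^{-m}y+\sum_{j=1}^ma^{-j}v=a^my-\sum_{j=0}^{m-1}a^jv. \]
The first sum is killed by $(u(p^r)-1)^{k-1}$, and the second by $(\bar u(p^r)-1)^{k-1}$. Letting $m\to\infty$, we see that both operators kill $y$. So does $\diag(1+p^r,1)-1$. The quotient of $\F[[K_r]]$ by the left ideal generated by these three elements is finite, as one sees in the graded ring. Hence $\OO[[K_r]]y$ is finitely generated over $\OO$.
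\end{proof}

\section{Modular symbols}\label{modsym}

\subsection{Definitions}

In this section $\omega$ is an even character modulo $N$, and $p$ is a prime with $\omega(p)=1$. Let $\FF_p$ be the set of newforms of character $\omega$ whose level is $Np^{c}$ for some $c=c(f)\ge0$. The local component $\pi_f$ of such a form at $p$ has trivial central character.

Let $\Delta$ be the group of divisors of degree zero on $\mathbf P^1(\Q)$. Consider the functions $\Phi\colon\Delta\times\GL_2(\A_\Q^{\mathrm{fin}})\to L$ such that:
\begin{enumerate}
\item $\Phi$ is additive in the first variable and continuous in the second;
\item $\Phi(\delta D,\delta g)=\Phi(D,g)$ for $\delta\in\GL_2(\Q)$;
\item $\Phi$ is right invariant under the prime-to-$p$ part of the adelic group $K_1(N)$, and the centre acts on it by the character attached to $\omega$.
\end{enumerate}
The group $G$ acts on them by right translation. Since $\Delta$ is finitely generated over $\Z[\Gamma_1(N)]$, they form a closed subspace of $C(K,L)^r$ for some $r$, and hence a Banach representation. It is the plus part of the compactly supported completed cohomology of \cite{Emerton}. Let $\Pi$ be its $N$-new part, that is, the common kernel of the two trace maps to level $N/r$ for all primes $r\mid N$. Let $M$ be the dual lattice of $\Pi$.

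The locally $W_k$-algebraic vectors are the classical modular symbols of weight $k$. By the Eichler--Shimura isomorphism and the theory of newforms, those in $\Pi\otimes\Qpb$ form the space
\begin{equation}\label{ES}
E_k\oplus\bigoplus_{f\in\FF_p\text{ of weight }k}V_f,\qquad V_f=\pi_f\otimes W_k.
\end{equation}
Here $E_k$ is Eisenstein, and $\dim\Hom_{K_2}(W_k,E_k)$ is bounded by a number of cusps, independently of $k$. In the notation of \S\ref{newvectors}, put $v_{f,\eta}=v_\eta\otimes\xi_k\in V_f$. We define the \emph{local sign} of $f$ to be $(-1)^{k/2-1}\eps(\pi_f)$.

Call a primitive character $\chi$ \emph{allowable} if $\chi^2=1$, its conductor $q$ is prime to $Np$, and $\chi(-1)=\chi(p)=1$. The trivial character is allowable. For such a $\chi$ we define $\lambda_\chi\in M$ by
\[ \lambda_\chi(\Phi)=\sum_{b\bmod q}\chi(b)\,\Phi\big((b/q)-(\infty),\,u(b/q)\big), \]
where $u(b/q)$ is placed at $p$. By (2) and (3), the value of $\Phi$ here depends only on $b/q$ modulo $\Z[1/p]$. Replacing $\Phi$ by $a\Phi$ or by $\diag(-1,1)\Phi$ replaces $b/q$ by $b/pq$ or by $-b/q$. Thus $\lambda_\chi$ is fixed by $a$ and by $\diag(-1,1)$. Up to a nonzero period, $\lambda_\chi(v_{f,1})$ equals
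\[ \sum_{b\bmod q}\chi(b)\int_{b/q}^{i\infty}f(z)(z-b/q)^{k/2-1}\,dz, \]
and therefore
\begin{equation}\label{birch}
\lambda_\chi(v_{f,1})=0\iff L(f\otimes\chi,k/2)=0.
\end{equation}

\subsection{Components}

Let $A\subset\End_G(M)$ be the commutative algebra generated by $Z$ and the Hecke operators $T_\ell$ for $\ell\nmid Np$. It embeds in $\End_Z(\mathrm m(M))$, so it is finite over $Z$. By strong multiplicity one, each $h\in A$ preserves $V_f$, and acts on it by a scalar $h(f)$.

\begin{defn}
A subset of $\FF_p$ is \emph{thin} if it has $O(p^nX)$ members with $c(f)\le2n$ and weight at most $X$, uniformly for $n\ge2$ and $X\ge2$.
\end{defn}

A set $\BB$ is thin if $\bigoplus_{f\in\BB}V_f$ embeds in $\Pi'\otimes\Qpb$ for some $\Pi'$ of rank zero. Indeed, Lemmas \ref{harris} and \ref{typespace} then bound the sum of $k-1$ over the members in question by $O(p^nX^2)$, and we sum over dyadic ranges of $k$.

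\begin{defn}
A \emph{component} is a nonzero closed subspace $\Pi'\subset\Pi$, stable under $G$ and $A$, whose dual lattice $Y$ is $\Lambda$-torsion-free and is such that every element of $A$ acts on $Y$ either as zero or injectively. A form $f$ \emph{lies on} a subrepresentation $\Pi'$ if $V_f\subset\Pi'\otimes\Qpb$.
\end{defn}

The algebra $A$ acts on a component through a domain, which we denote by $B$.

\begin{lemma}\label{components}
\begin{enumerate}
\item There are finitely many components such that every $f\in\FF_p$ outside a thin set lies on one of them.
\item Let $\Pi'$ be a component and let $0\ne h\in B$. The forms on $\Pi'$ with $h(f)=0$ make up a thin set.
\item Let $\tau$ be a character or a cuspidal representation of $\PGL_2(\F_p)$, and let $j\in\{0,2\}$. For $\Pi'$ and $h$ as in (2) and $X$ large, there are $\gg X^2$ forms $f$ on $\Pi'$ of weight $k\le X$ such that $k\equiv j\pmod4$, $h(f)\ne0$, and $\pi_f|_K$ contains $\tau$.
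\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) for the forms on any $A$-stable subrepresentation $\Pi'$, by induction on its rank. The $\Lambda$-torsion submodule of the dual lattice $Y$ is stable under $G$ and $A$. Dividing by it replaces $\Pi'$ by a subrepresentation with quotient of rank zero, and the forms which are lost make up a thin set. So suppose that $Y$ is nonzero and torsion-free. If $\Pi'$ is not a component, some $h\in A$ is neither zero nor injective on $Y$. The kernel and image of $h$ on $\Pi'$ then both have positive rank, so both have smaller rank than $\Pi'$. Every form on $\Pi'$ lies on one of them, which completes the induction.

In (2), $Y/hY$ has rank zero because $h$ is injective on $Y$. It is dual to the kernel of $h$ on $\Pi'$, which contains the relevant $V_f$.

For (3), apply Lemma~\ref{lower} and \eqref{ES}. If $\pi_f$ contains $\tau$, then it does so once, and $c(f)\le3$. The Eisenstein part contributes $O(X)$, and by (2) so do the forms with $h(f)=0$.
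\end{proof}

\subsection{Central values on a component}

We can now prove the dichotomy on which the argument rests. It will matter that the element $h$ does not depend on $\chi$.

\begin{theorem}\label{dichotomy}
Let $\Pi'$ be a component. There is a nonzero $h\in B$ such that, for each allowable $\chi$ and each $s=\pm1$, one of the following holds:
\begin{enumerate}
\item[(a)] $L(f\otimes\chi,k/2)=0$ for every $f$ on $\Pi'$ of local sign $s$ with $h(f)\ne0$;
\item[(b)] the forms $f$ on $\Pi'$ of local sign $s$ with $L(f\otimes\chi,k/2)=0$ make up a thin set.
\end{enumerate}
\end{theorem}

Let $Y$ be the dual lattice of $\Pi'$. Since $Y$ is torsion-free, $\gamma-1$ is injective on it. Hence $H_2(Y)=0$, and
\[ \HH:=H_1(Y)=\ker(a-1\mid Y_\gamma). \]
This module contains the image of every $\lambda_\chi$. Conjugation by $w$ inverts $\gamma$ and $a$, so the commuting involutions $w$ and $\diag(-1,1)$ act on $\HH$; the second acts trivially if $p$ is odd. Thus $\HH[1/p]$ is the sum of $2e$ joint eigenspaces. We shall show that each has rank one over $B$.

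For $f$ on $\Pi'$, let $\gp\subset B$ be the kernel of $h\mapsto h(f)$, and let $\kappa=(B/\gp)[1/p]$, a finite extension of $L$. Put $Y_f=Y/\gp Y$. Then $Y_f[1/p]$ is dual to $\Pi_f=\Pi'[\gp]$. This is a Banach representation over $\kappa$, whose locally $W_k$-algebraic vectors form a model of $V_f$.

\begin{lemma}\label{basechange}
The $B$-modules $H_i(Y)$ are finitely generated. There is a nonzero $h\in pB$ such that the eigenspaces of $\HH[1/h]$ are free over $B[1/h]$, and such that $H_i(Y)\otimes_B\kappa\cong H_i(Y_f)[1/p]$ whenever $h(f)\ne0$.
\end{lemma}

\begin{proof}
We prove finite generation for every $A$-stable subquotient $Y'$ of $Y$. Let $t_1,\dots,t_r$ generate the Jacobson radical of $A$. If they all kill $Y'$, then $\mathrm m(Y')$ is finite, so $Y'$ has finite length and Lemma~\ref{euler} applies. Now suppose that $t_1,\dots,t_{j-1}$ kill $Y'$, and argue by descending induction on $j$. The modules $Y'/t_jY'$ and $Y'[t_j]$ have finitely generated homology. Hence so does the cone of $t_j$ on the Koszul complex of $Y'$. The homology of this cone contains $H_i(Y')/t_jH_i(Y')$, and we conclude by Nakayama's lemma for compact modules.

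By generic freeness, choose $h$ so that $\mathrm m(Y)$, $H_0(Y)$ and the eigenspaces become free over $B[1/h]$. Suppose $h(f)\ne0$ and $j>0$. Then $\Tor_j^B(H_i(Y),B/\gp)$ is killed by a power of $p$. So is
\[ \mathrm m(\Tor_j^B(Y,B/\gp))=\Tor_j^B(\mathrm m(Y),B/\gp), \]
and hence so is $\Tor_j^B(Y,B/\gp)$. Tensor the Koszul complex of $Y$ with a resolution of $B/\gp$ by free modules of finite rank. Both spectral sequences of this double complex degenerate after inverting $p$, and comparing them gives the isomorphism.
\end{proof}

Fix such an $h$.

\begin{lemma}\label{evaluation}
If $h(f)\ne0$, then evaluation at $v_{f,\eta}$ is a nonzero linear form on $\HH\otimes_B\kappa$. It factors through the eigenspace on which $\diag(-1,1)$ acts by $\eta(-1)$ and $w$ acts by $(-1)^{k/2-1}\eta(-1)\eps(\pi_f\otimes\eta)$.
\end{lemma}

\begin{proof}
The second assertion follows from \S\ref{newvectors}. Suppose that the linear form is zero. By Lemma~\ref{basechange} and \eqref{edge}, the continuous linear form $v_{f,\eta}$ on $(Y_f)_\gamma$ vanishes on the kernel of $a-1$. It therefore comes from a continuous linear form on the image of $a-1$. The cokernel $H_0(Y_f)$ is finitely generated over $\OO$, so this last form extends continuously to $(Y_f)_\gamma$. In other words, $v_{f,\eta}=(a-1)y$ for some $y\in\Pi_f$ fixed by $\gamma$.

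By Lemma~\ref{mautner}, $y$ is $K$-finite. The Lie algebra of $G$ acts semisimply on the $K$-finite vectors, and the projection to the $W_k$-isotypic part commutes with $G$. So we may assume that $y\in V_f$. Since $\gamma$ fixes $y$, we have $y=y_0\otimes\xi_k$, and we may project $y_0$ to $\pi_f^\eta$. Then $v_\eta\in(a-1)\pi_f^\eta$, contrary to \S\ref{newvectors}.
\end{proof}

\begin{lemma}\label{rankone}
Each of the $2e$ eigenspaces of $\HH[1/h]$ has rank one.
\end{lemma}

\begin{proof}
By Lemma~\ref{components}(3) with $\tau$ trivial, there are forms on $\Pi'$ with $h(f)\ne0$, with $\pi_f$ unramified, and with either value of $(-1)^{k/2-1}$. Applying Lemma~\ref{evaluation} to them, for every $\eta$, shows that no eigenspace is zero. It remains to prove that $\HH$ has rank at most $2e$.

Taking $\tau$ cuspidal instead, we find $f$ on $\Pi'$ with $h(f)\ne0$ and $\pi_f$ supercuspidal. The representation $\Pi_f$ has finite length, since $\mathrm m(Y_f)$ is finite over $\OO$. Extend scalars so that its constituents are absolutely irreducible. One of them contains $V_f$, and is therefore non-ordinary. By Thm.~\ref{blocks}(2), $\Pi_f$ is a sum of copies of this constituent. As $V_f$ occurs only once, $\Pi_f$ is absolutely irreducible.

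Now $H_0(Y_f)[1/p]=0$ by Lemma~\ref{mautner}(1), and $H_2(Y_f)[1/p]=0$ by Lemma~\ref{basechange}. So the rank of $\HH$ is $\dim H_1-\dim H_0-\dim H_2$ for $Y_f[1/p]$. The Koszul complex of the dual lattice of $\Pi_f$ consists of flat modules over the ring of integers and has finitely generated homology. Hence this alternating sum may be computed on the reduction. By Lemma~\ref{euler} and Thm.~\ref{blocks}(3), it is at most $2e$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{dichotomy}]
Let $z$ generate the eigenspace of $\HH[1/h]$ on which $\diag(-1,1)$ acts by $1$ and $w$ acts by $s$. Write the projection of $\lambda_\chi$ to this eigenspace as $h^{-j}h'z$, with $h'\in B$. If $f$ has local sign $s$ and $h(f)\ne0$, then Lemma~\ref{evaluation} and \eqref{birch} show that $L(f\otimes\chi,k/2)=0$ if and only if $h'(f)=0$. Thus (a) holds if $h'=0$. Otherwise (b) holds, by Lemma~\ref{components}(2) applied to $hh'$.
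\end{proof}

\section{Quadratic twists}

From now on $\omega$ is nontrivial. Let $\FF$ be the set of newforms of level $N$ and character $\omega$. A subset of $\FF$ is \emph{large} if it has $\gg X^2$ members of weight at most $X$ for all sufficiently large $X$. For a prime $\ell\equiv1\pmod4$, let $\chi_\ell$ be the quadratic character modulo $\ell$.

\begin{prop}\label{simultaneous}
Let $\BB_1,\dots,\BB_m$ be large subsets of $\FF$, and let $D$ be a positive multiple of $8N$. There is a prime $\ell\equiv1\pmod D$ such that each $\BB_i$ contains a form $f$ with $L(f\otimes\chi_\ell,k/2)\ne0$.
\end{prop}

We prove this in the next two subsections, which are independent of the $p$-adic theory.

\subsection{Mean values}

Choose $c>0$ such that each $\BB_i$ has at least $cX^2$ members of weight in $[cX,X]$, for all large $X$. On the forms in $\FF$ with weight in this range, define a measure by
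\[ \mu(f)=\frac{\nu_f}{X^2},\qquad \nu_f=\frac{\Gamma(k)}{(4\pi)^k\langle f,f\rangle}. \]
We write $\norm{\cdot}$ for the norm of $L^2(\mu)$, and put $t_f(n)=a_n(f)/n^{(k-1)/2}$.

In Petersson's formula for $S_k(N,\omega)$, the off-diagonal term is $O(e^{-k})$ when both indices are at most $X^{3/4}$. Discarding the oldforms by positivity, we obtain
\begin{equation}\label{short}
\Big\|\sum_{n\le X^{3/4}}c_nt_f(n)\Big\|^2\ll\sum\abs{c_n}^2.
\end{equation}
For $T\le X^3$, the spectral large sieve (\cite[Thm.~2]{DI}, and \cite[Prop.~4.7]{Drappeau} for forms with character) gives
\begin{equation}\label{long}
\Big\|\sum_{n\le T}c_nt_f(n)\Big\|^2\ll_\epsilon X^\epsilon(1+T/X^2)\sum\abs{c_n}^2.
\end{equation}
For a prime $r\nmid N$, fix a square root of $\omega(r)$ and write $t_f(r)=\omega(r)^{1/2}x_f(r)$, so that $x_f(r)\in[-2,2]$. Apply Petersson's formula with indices $1$ and $r^ir'^j$, for distinct such primes $r,r'$, to an orthogonal basis of Hecke eigenforms. It shows that the weighted distribution of $(x_f(r),x_f(r'))$ tends to a product of Sato--Tate measures. Hence for a closed set $\Omega\subset[-2,2]^2$ we have
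\begin{equation}\label{satotate}
\limsup_{X\to\infty}\mu\{f:(x_f(r),x_f(r'))\in\Omega\}\ll\operatorname{area}(\Omega).
\end{equation}

\begin{lemma}\label{mass}
There is a $\delta>0$ such that $\mu(\BB_i)\ge\delta$ for all $i$ and all large $X$.
\end{lemma}

\begin{proof}
Let $R_f$ be the residue at $s=1$ of $\sum_{(n,N)=1}\abs{t_f(n)}^2n^{-s}$. The Rankin--Selberg method gives $R_f\asymp1/\nu_f$. The convexity bound for the adjoint $L$-function gives
\[ \sum_{(n,N)=1}\abs{t_f(n)}^2e^{-n/T}=R_fT+O(T^{1/2}X^{1/2+\epsilon}). \]
Take $T=X^{1.01}$ and insert the identity $\abs{t_f(n)}^2=\sum_{d\mid n}\bar\omega(d)t_f(d^2)$. We find that $R_f=\sum_{d\le X^{1.02}}c_dt_f(d^2)+o(1)$, where the $c_d$ are independent of $f$ and $\abs{c_d}\le1/d$. Applying \eqref{short} to the terms with $d\le X^{3/8}$ and \eqref{long} to the others, we get $\norm{R_f}\ll1$. Therefore $c\le\int_{\BB_i}\nu_f^{-1}\,d\mu\ll\mu(\BB_i)^{1/2}$.
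\end{proof}

\subsection{Averages of twists}

Let $y$ be a fixed number exceeding the prime factors of $D$. Call a positive integer \emph{smooth} if all its prime factors are at most $y$, and \emph{rough} if they all exceed $y$. Fix a reduced residue class modulo $D\prod_{r\le y}r$ which is $1$ modulo $D$, the product being over primes. Let $\mathcal P$ be the set of primes $\ell\le P=X^{1/10}$ in this class. The characters $\chi_\ell$ with $\ell\in\mathcal P$ agree on smooth integers, so
\[ E(f)=\sum_{n\text{ smooth}}\frac{t_f(n)\chi_\ell(n)}{\sqrt n} \]
does not depend on $\ell$. It is a finite Euler product, and $\abs{E(f)}\asymp_y1$.

Since $\ell\equiv1\pmod{8N}$, the forms $f$ and $f\otimes\chi_\ell$ have the same root number $\eps_f$. The approximate functional equation \cite[Thm.~5.3]{IK} reads
\begin{equation}\label{afe}
L(f\otimes\chi_\ell,k/2)=S_\ell(f)+\eps_f\overline{S_\ell(f)},
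\end{equation}
where
\[ S_\ell(f)=\sum_n\frac{t_f(n)\chi_\ell(n)}{\sqrt n}U_k\Big(\frac n{\ell\sqrt N}\Big),\qquad
U_k(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k/2+s)}{\Gamma(k/2)}\frac{e^{s^2}}{(2\pi x)^s}\frac{ds}s. \]
For each fixed $j>0$ and large $k$, we have $U_k(x)=1+O((x/k)^j)$ and $U_k(x)=O((x/k)^{-j})$.

\begin{lemma}\label{average}
Let $\mathcal S\subset\mathcal P$ be any subset with $\abs{\mathcal S}\ge\abs{\mathcal P}/m$, and let $S(f)$ be the mean of $S_\ell(f)$ over $\ell\in\mathcal S$. Then
\[ \norm{S/E-1}^2\le C_0m/y+o(1)\qquad(X\to\infty), \]
uniformly in $\mathcal S$, with a constant $C_0$ independent of $y$.
\end{lemma}

\begin{proof}
For $\operatorname{Re}s\ge0$, let $b_s(n)$ be the mean of $\chi_\ell(n)(\ell/P)^s$ over $\mathcal S$. We use the following bound for bilinear forms in the Jacobi symbol \cite[Lemma~15]{FK}: a sum $\sum\alpha_\ell\beta_n(\frac n\ell)$ over odd squarefree $\ell\le P$ and $n\le T$, with bounded coefficients, is $O(PT\min(P,T)^{-1/3})$. It gives
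\[ \sum_{n\le T\text{ odd, squarefree}}\abs{b_s(n)}\ll_{y,m}T\min(P,T)^{-1/3}\log P. \]
Write a rough integer $n\le X^2$ as $n_0d^2$ with $n_0$ squarefree. Then $b_s(n)=b_s(n_0)+O_{y,m}(P^{-1/2})$. If $n>T$, then $d>T^{1/4}$ or $n_0>T^{1/2}$. Treating these two cases in turn, we obtain
\begin{equation}\label{tail}
\sum_{T<n\le X^2,\ n\text{ rough}}\frac{\abs{b_s(n)}^2}n\ll_{y,m}\min(P,T)^{-1/6}(\log P)^2.
\end{equation}

Let $T_0=(\log P)^{20}$. By quadratic reciprocity and the Siegel--Walfisz theorem, the vectors $(\chi_\ell(n_0))_{\ell\in\mathcal P}$, for distinct rough squarefree $n_0\le T_0$, have inner products $o(\abs{\mathcal P}/T_0)$. Their Gram matrix thus has norm at most $2\abs{\mathcal P}$. Pairing them with the characteristic function of $\mathcal S$ gives $\sum\abs{b_0(n_0)}^2\le2m$. A rough $n>1$ has $n_0>y$ or $d>y$. Together with \eqref{tail} for $T=T_0$, this shows that $\sum\abs{b_0(n)}^2/n\ll m/y+o(1)$, the sum being over rough $n$ with $1<n\le X^2$. So by \eqref{short} the function
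\[ \Xi(f)=\sum_{1<n\le X^{1/2},\ n\text{ rough}}\frac{t_f(n)b_0(n)}{\sqrt n} \]
satisfies $\norm\Xi^2\le C_0m/y+o(1)$.

It remains to show that $\norm{S-E(1+\Xi)}=o(1)$. In the sum defining $S$, write $n=n_1n_2$ with $n_1$ smooth and $n_2$ rough. Consider first the terms with $n_1\le X^{1/4}$ and $n_2\le X^{1/2}$. In these we may replace $U_k$ by $1$ with negligible error, and they contribute $(E+O_y(X^{-1/9}))(1+\Xi)$. The terms with $n>X^{6/5}$ are negligible. In the remaining terms, insert the integral for $U_k$, taken along $\operatorname{Re}s=\epsilon$. By Minkowski's inequality and \eqref{long}, their contribution has squared norm
\[ \ll X^{O(\epsilon)}\sup_{\operatorname{Re}s=\epsilon}\sum\frac{\abs{b_s(n_2)}^2}{n_1n_2}, \]
the sum being over $n_1n_2\le X^{6/5}$ with $n_1>X^{1/4}$ or $n_2>X^{1/2}$. By \eqref{tail} this is $\ll_{y,m}X^{O(\epsilon)}(X^{-1/5}+P^{-1/6})$, which is $o(1)$ for small $\epsilon$.
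\end{proof}

\begin{proof}[Proof of Prop.~\ref{simultaneous}]
Say that $\ell$ \emph{kills} $\BB_i$ if $L(f\otimes\chi_\ell,k/2)=0$ for all $f\in\BB_i$. Suppose that every prime $\ell\equiv1\pmod D$ kills some $\BB_i$.

Choose distinct primes $r_0,\dots,r_m$, not dividing $D$, with $\omega(r_j)\ne1$. Changing $\chi_\ell(r_j)$ from $1$ to $-1$ multiplies the Euler factor of $E(f)$ at $r_j$ by
\[ \rho_j(f)=\frac{z_j-x_f(r_j)}{z_j+x_f(r_j)},\qquad z_j=r_j^{1/2}\omega(r_j)^{-1/2}+r_j^{-1/2}\omega(r_j)^{1/2}. \]
Because $\omega(r_j)\ne1$, the number $z_j$ is not real. Hence $\arg\rho_j$ is a nonconstant analytic function of $x_f(r_j)$. By \eqref{satotate}, there is a $\theta\in(0,1)$ with the following property. For $j\ne j'$ and $X$ large, the forms for which $\arg(\rho_j/\rho_{j'})$ is within $\theta$ of $\pi\Z$ have measure less than $\delta/2$.

Now take $y$ to exceed the $r_j$ and the prime factors of $D$, and so large that $C_0m/y<\delta\theta^2/100$. For each $j$, choose the residue class defining $\mathcal P=\mathcal P_j$ so that $\chi_\ell(r_j)=-1$ and $\chi_\ell(r)=1$ for all other primes $r\le y$. The corresponding Euler products satisfy $E_j/E_{j'}=\rho_j/\rho_{j'}$.

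Let $X$ be large. For each $j$ there is a subset $\mathcal S_j\subset\mathcal P_j$, of size at least $\abs{\mathcal P_j}/m$, whose members all kill the same set. There are $m+1$ values of $j$, so two of them, say $j$ and $j'$, give the same set $\BB_i$. Let $S^{(j)}$ and $S^{(j')}$ be the corresponding means. For $f\in\BB_i$, Eq.~\eqref{afe} shows that both lie on the real line $\{z: z+\eps_f\bar z=0\}$ in $\C$.

On the other hand, Lemma~\ref{average} shows that $\abs{S^{(j)}/E_j-1}\le\theta/4$ outside a set of measure less than $\delta/4$, and likewise for $j'$. By Lemma~\ref{mass}, some $f\in\BB_i$ avoids all three exceptional sets. For this $f$ the two means are nonzero, and the argument of their ratio differs from $\arg(\rho_j/\rho_{j'})$ by less than $\theta$. So their ratio is not real, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of Thm.~\ref{main}}

By summing over the divisors of $N$ modulo which $\omega$ is defined, we reduce to showing that the forms in $\FF_p$ with $L(f,k/2)=0$ make up a thin set. Fix components as in Lemma~\ref{components}(1), and for each of them an element $h$ as in Thm.~\ref{dichotomy}. To a pair $(\Pi',s)$ we attach the set of forms of level $N$ on $\Pi'$ which have local sign $s$ and satisfy $h(f)\ne0$. For such forms the local sign is $(-1)^{k/2-1}$. So these sets $\BB_1,\dots,\BB_m$ are large, by Lemma~\ref{components}(3).

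Suppose that the theorem is false. Then alternative (a) of Thm.~\ref{dichotomy} holds for $\chi=1$ and some pair $(\Pi',s)$. Hence $L(f,k/2)=0$ on a large subset of $\FF$.

Let $\ell\equiv1\pmod{8Np}$ be any prime. Then $\omega(\ell)=1$, so \S\ref{modsym} applies with $\ell$ in place of $p$. A large subset of $\FF$ is not thin in $\FF_\ell$. Therefore alternative (a) holds for $\chi=1$, some component at $\ell$, and some sign $s'$. Apply Lemma~\ref{components}(3) to this component, with $\tau=\chi_\ell\circ\det$. The forms whose local component contains $\tau$ are the twists $f\otimes\chi_\ell$ with $f\in\FF$. Their local sign is $(-1)^{k/2-1}$, which we can make equal to $s'$ by choosing $k$ modulo $4$. We conclude that $L(f\otimes\chi_\ell,k/2)=0$ for all $f$ in a large subset of $\FF$.

Now return to the prime $p$, for which $\chi_\ell$ is allowable. The set just found is not thin in $\FF_p$, so alternative (a) holds for $\chi_\ell$ and one of the pairs $(\Pi',s)$. Thus $L(f\otimes\chi_\ell,k/2)$ vanishes identically on one of the sets $\BB_i$. As this holds for every prime $\ell\equiv1\pmod{8Np}$, it contradicts Prop.~\ref{simultaneous}. \qed

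\begin{rmk}\label{twists}
Let $\chi$ be a primitive non-real character of conductor $q$, and let $p\nmid N$ satisfy $\chi(p)=\pm1$. The map $f\mapsto f\otimes\chi$ embeds the newforms of trivial character and level dividing $Np^n$ into those of character $\chi^2$ and level dividing $Nq^2p^n$. So only $O(p^{n/2}X)$ of the former have weight $k\le X$ and $L(f\otimes\chi,k/2)=0$.
\end{rmk}

\begin{proof}[Proof of Cor.~\ref{ranks}]
Every character $\chi$ of $\Gal(F/\Q)$ has $\chi(p)=\pm1$, and the real ones are the characters of $\Gal(F_0/\Q)$. Call a newform $f$ of weight two and trivial character \emph{exceptional} if $L(f\otimes\chi,1)=0$ for one of the non-real $\chi$. This property is stable under Galois conjugation \cite{Shimura}. By Remark~\ref{twists}, there are $O(p^{c/2})$ exceptional forms of level dividing $Np^c$. If $f$ is not exceptional, then Kato's theorem \cite[Cor.~14.3]{Kato} shows that the associated abelian variety $A_f$ has the same rank over $F$ as over $F_0$.

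For the exceptional forms we use the bound $\rank A_f(F)\ll\dim A_f$, which is uniform in $c$. To prove it, replace $A_f$ by an isogenous variety on which the maximal order of the Hecke field acts, and let $\mathfrak P$ be a prime of that order above $p$. By descent, $\rank A_f(F)/\dim A_f$ is at most the dimension of $H^1(\Gal(F_S/F),A_f[\mathfrak P])$ over the residue field, where $F_S$ is the maximal extension unramified outside $Np\infty$. This dimension is bounded. Indeed, only finitely many systems of Hecke eigenvalues modulo $p$ occur in tame level $N$, so the semisimplification of $A_f[\mathfrak P]\otimes\overline\F_p$ ranges over a finite set.

Finally, a form whose level has $p$-part $p^c$ occurs $O(n-c+1)$ times in $J_0(Np^n)$, and $\sum_{c\le n}(n-c+1)p^{c/2}=O(p^{n/2})$.
\end{proof}

\section{Examples}

\begin{example}
Let $\omega$ be the quadratic character modulo $5$. The spaces $S_k(5,\omega)$ with $k\le X$ contain about $X^2/8$ newforms, and all but $O(X)$ of them have nonzero central value. Since $\omega(11)=1$, the theorem also shows that only $O(11^{n/2})$ newforms of weight two, level $5\cdot11^n$ and character $\omega$ have $L(f,1)=0$.
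\end{example}

\begin{example}
Let $\chi_1,\dots,\chi_r$ be any non-real Dirichlet characters. By Remark~\ref{twists}, all but $O(X)$ of the eigenforms of level one and weight $k\le X$ satisfy
\[ L(f\otimes\chi_1,k/2)\cdots L(f\otimes\chi_r,k/2)\ne0. \]
\end{example}

\begin{example}
Let $F$ be the cubic subfield of $\Q(\zeta_7)$, so that $F_0=\Q$. The prime $13$ splits in $F$. The Jacobian $J_0(13^n)$ has dimension of order $13^n$, and its ranks over $F$ and over $\Q$ differ by $O(13^{n/2})$. The prime $2$ is inert in $F$, and we do not obtain the corresponding statement for $J_0(2^n)$. In that case the twisted forms are not self-dual at $2$, and Thm.~\ref{dichotomy} is not available.
\end{example}

\begin{thebibliography}{BKNO}

\bibitem[AB]{AB} K. Ardakov and K. A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

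\bibitem[AL]{AL} A. O. L. Atkin and W.-C. W. Li, \emph{Twists of newforms and pseudo-eigenvalues of $W$-operators}, Invent. Math. \textbf{48} (1978).

\bibitem[Be]{Berger} L. Berger, \emph{Repr\'esentations modulaires de $\GL_2(\Q_p)$ et repr\'esentations galoisiennes de dimension $2$}, Ast\'erisque \textbf{330} (2010).

\bibitem[BKNO]{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.

\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009).

\bibitem[Ca]{Casselman} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. \textbf{201} (1973).

\bibitem[Co]{Colmez} P. Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

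\bibitem[CDP]{CDP} P. Colmez, G. Dospinescu and V. Pa\v{s}k\={u}nas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}, Cambridge J. Math. \textbf{2} (2014).

\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982).

\bibitem[DDMS]{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[Dr]{Drappeau} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. Lond. Math. Soc. \textbf{114} (2017).

\bibitem[Du]{Duke} W. Duke, \emph{The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. \textbf{119} (1995).

\bibitem[Em]{Emerton} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

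\bibitem[EP]{EP} M. Emerton and V. Pa\v{s}k\={u}nas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. \textbf{7} (2020).

\bibitem[FK]{FK} \'E. Fouvry and J. Kl\"uners, \emph{On the $4$-rank of class groups of quadratic number fields}, Invent. Math. \textbf{167} (2007).

\bibitem[Ha]{Harris} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. \textbf{39} (1979); correction, \textbf{121} (2000).

\bibitem[He]{Herr} L. Herr, \emph{Sur la cohomologie galoisienne des corps $p$-adiques}, Bull. Soc. Math. France \textbf{126} (1998).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000).

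\bibitem[Ka]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Mollification of the fourth moment of automorphic $L$-functions and arithmetic applications}, Invent. Math. \textbf{142} (2000).

\bibitem[LW]{LW} D. Loeffler and J. Weinstein, \emph{On the computation of local components of a newform}, Math. Comp. \textbf{81} (2012).

\bibitem[Ma]{Marshall} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012).

\bibitem[PT]{PT} V. Pa\v{s}k\={u}nas and S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma \textbf{9} (2021); arXiv:2104.08948.

\bibitem[PS]{PollackSerban} R. Pollack and V. Serban, \emph{Non-vanishing of critical $L$-values in Hida families}, arXiv:2208.02769.

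\bibitem[Ro]{Rohrlich} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Banach space representations and Iwasawa theory}, Israel J. Math. \textbf{127} (2002).

\bibitem[Sh]{Shimura} G. Shimura, \emph{On the periods of modular forms}, Math. Ann. \textbf{229} (1977).

\bibitem[Xu]{Xue} H. Xue, \emph{Proportion of Hecke eigenforms with nonzero central $L$-values II}, arXiv:2612.44072.

\end{thebibliography}

\end{document}
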